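\documentclass[11pt,reqno]{amsart}
\usepackage{amsthm,amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem*{lemmaA}{Lemma A}

\theoremstyle{definition}
\newtheorem*{definition*}{\sc Definition}
\newtheorem{example}{\bf Example}
\newtheorem{remark}{\bf Remark}

\newcommand{\loc}{{\rm loc}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Brownian motion with general supercritical drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Harnack inequality for $-\Delta+b\cdot\nabla$ in $\mathbb R^d$, $d\geq 2$, holds with a constant that depends only, and exponentially, on $\int|b|^{d-1}$. The exponent $d-1$ is below the scaling-critical exponent $d$, and neither smallness nor a condition on ${\rm div}\,b$ is required. In particular, the Harnack and H\"older estimates hold on all scales for drifts of arbitrary magnitude in the weak $L^d$ class. For $d\geq 3$ we allow measurable coefficients in divergence form, and deduce that the regularizations of the equation $dX(t)=-b(X(t))dt+\sqrt2\,dW(t)$ with $|b|\in L^{d-1}$ are tight for every initial point, so the process passes through blow-ups with continuous trajectories. The exponent $d-1$ and the form of the constant are optimal.
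\end{abstract}

\maketitle

We write $B_r(x)$ for the open ball in $\mathbb R^d$, $B_r:=B_r(0)$, $f_B$ for the mean of $f$ over $B$, $|A|$ for the Lebesgue measure of $A$, and $\mathcal H^s$ for the Hausdorff measure. The Morrey class $M_p$ consists of the vector fields $b$ with $\sup_{x,r}r^{p-d}\int_{B_r(x)}|b|^p<\infty$. For $p<d$ it contains the weak $L^d$ class. Unless stated otherwise, the constants $C$, $c$ depend only on $d$ and on the ellipticity constant $\sigma$ introduced below.

\medskip

\textbf{1.~}How singular can $b:\mathbb R^d\to\mathbb R^d$ be in the stochastic differential equation (SDE)
\begin{equation}
\label{sde}
X(t)=x-\int_0^t b(X(s))ds+\sqrt2\,W(t),\quad t\geq0,
\end{equation}
if the drift is \textit{general}, that is, if only $|b|$ is restricted? After the work of Bass and Chen \cite{BC} on the Kato class, Kinzebulatov and Sem\"enov \cite{KS1} constructed a weak solution, for every $x$, when $b$ is weakly form-bounded with a small bound. This covers $L^d$ and small drifts in weak $L^d$. Krylov \cite{Kr1,Kr2} treated $L^d$ and small Morrey drifts together with irregular diffusion coefficients, and form-bounded drifts are now covered for all form-bounds $\delta<4$ \cite{KS2,KS3,KV}. See the survey \cite{K}.

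Two barriers are common to these results. The first is scaling: the hypotheses are at best invariant under $b\mapsto rb(r\,\cdot)$, which on the Lebesgue scale means $p\geq d$. The second is magnitude: the Hardy drift $\kappa|x|^{-2}x$ is admitted only below a threshold, since for $\kappa\geq d$ it traps the process at the origin and \eqref{sde} has no weak solution starting there \cite{KS1}. Supercritical time-independent drifts have been treated under hypotheses on ${\rm div}\,b$ \cite{ZZ,KS2,KV}.

The situation is the same for the elliptic equation. For general drifts the Harnack inequality is known in $L^d$ \cite{St,Sa} and in critical classes with a bound on the magnitude. Large critical drifts have required a condition on ${\rm div}\,b$ \cite{NU}. For divergence-free drifts, Albritton and Dong \cite{AD} proved a single-scale Harnack inequality in the sharp range $p>\frac{d-1}{2}$, and Silvestre, Vicol and Zlato\v{s} \cite{SVZ} obtained a modulus of continuity in the plane that depends only on $\|b\|_1$.

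We show that, for general drifts, the Harnack inequality and the continuity of trajectories survive beyond both barriers, down to $p=d-1$ and no further.

\medskip

\textbf{2.~}Let $a$ be a measurable symmetric matrix, $\sigma I\leq a\leq\sigma^{-1}I$, and
$$
\Lambda\equiv\Lambda(b):=-\nabla\cdot a\nabla+b\cdot\nabla.
$$
For bounded $b$, a solution (supersolution) is a continuous function $u\in W^{1,2}_{\loc}$ with $\Lambda u=0$ ($\Lambda u\geq0$) in the weak sense.

\begin{definition*}
The cost of the drift on $B_r(x)$ is the number
$$
E(x,r):=1+\frac1r\int_{B_{2r}(x)}|b|^{d-1}dy.
$$
\end{definition*}

Under the rescaling that maps $B_{2r}(x)$ onto $B_2$, $E(x,r)$ becomes $E(0,1)$.

\begin{theorem}[Main result]
\label{thm1}
Let $d\geq3$, or let $d=2$ and $a=I$. There is a constant $C=C(d,\sigma)$ such that, for every bounded measurable $b$, the following is true.

\smallskip

{\rm(\textit{i})} Every solution $u\geq0$ in $B_{2r}(x)$ satisfies
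$$
\sup_{B_r(x)}u\leq e^{CE(x,r)}\inf_{B_r(x)}u.
$$

{\rm(\textit{ii})} Let $d\geq3$. If $u\geq0$ is a supersolution in $B_{2r}(x)$, and $u\geq1$ on at least half of $B_r(x)$, then $u\geq e^{-CE(x,r)}$ everywhere in $B_r(x)$.
\end{theorem}

The constant does not depend on $\|b\|_\infty$. In the plane it depends only on the $L^1$ norm of the drift. At the critical level we obtain estimates without any restriction on the magnitude.

\begin{corollary}
\label{cor1}
Let $d$, $a$ be as in Theorem \ref{thm1}, and let $b$ be locally bounded.

\smallskip

{\rm(\textit{i})} If $K:=\sup_{x,r}r^{-1}\int_{B_r(x)}|b|^{d-1}<\infty$, e.g.\,if $b$ is in weak $L^d$, then the Harnack inequality holds in every ball with constant $e^{C(1+K)}$. Every solution in $B_r(x)$ satisfies
$$
\osc_{B_s(x)}u\leq C'(s/r)^\alpha\osc_{B_r(x)}u,\quad 0<s<r,
$$
where $C'$ and $\alpha>0$ depend only on $d$, $\sigma$, $K$.

\smallskip

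{\rm(\textit{ii})} If $\liminf_{r\to\infty}r^{-1}\int_{B_r}|b|^{d-1}<\infty$, then every non-negative solution in $\mathbb R^d$ is constant.
\end{corollary}

As in \cite{KS1}, a locally unbounded drift is approached by regularization. Put
\begin{equation}
\label{bn}
b_n:=\mathbf 1_{\{|b|\leq n\}}b.
\end{equation}

\begin{corollary}
\label{cor2}
Let $d\geq3$, $|b|\in L^p(B_2)$, $d-1\leq p<d$. Let $u_n\geq0$ solve $\Lambda(b_n)u_n=0$ in $B_2$, $u_n(0)=1$. Then a subsequence converges weakly in $W^{1,2}_{\loc}$ to a weak solution $u$ of $\Lambda(b)u=0$ that is locally bounded away from $0$ and $\infty$. This solution is H\"older continuous at every point outside a set of zero $\mathcal H^{d-p}$ measure, and is locally H\"older continuous if $b\in M_{d-1}$.
\end{corollary}

\begin{remark}
The usual evidence that $L^d$ is the limit for the Harnack inequality is the function $u=|x|^2$, which solves $-\Delta u+d|x|^{-2}x\cdot\nabla u=0$ and vanishes at the origin. This function violates the minimum principle. Theorem \ref{thm1} shows that such behaviour is never seen by the regularized equations.
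\end{remark}

\textbf{3.~}Whenever we speak of the SDE, $a=I$. For bounded $b$, let $\mathbb P_x(b)$ be the law on $C([0,\infty[,\mathbb R^d)$ of the unique weak solution to \eqref{sde}. For a Borel field $b$ and a trajectory $X$, the blow-up time of the drift is
$$
\zeta:=\lim_k\zeta_k,\qquad \zeta_k:=k\wedge\inf\Bigl\{t:\int_0^t|b(X(s))|^2ds\geq k\Bigr\}.
$$

\begin{theorem}
\label{thm2}
Let $d\geq3$.

\smallskip

{\rm(\textit{i})} If $b$ is bounded, then for all $x\in\mathbb R^d$ and $r,t>0$
$$
\mathbb P_x(b)\Bigl[\sup_{s\leq t}|X(s)-x|\geq r\Bigr]\leq2\exp\Bigl(-e^{-CE(x,r)}\,\frac{r^2}{t}\Bigr).
$$

{\rm(\textit{ii})} If the fields $b_n$ are bounded and $\sup_{n,z}\int_{B_1(z)}|b_n|^{d-1}<\infty$, then for every $x$ the laws $\mathbb P_x(b_n)$ are tight on $C([0,\infty[,\mathbb R^d)$.

\smallskip

Now let $\sup_z\int_{B_1(z)}|b|^{d-1}<\infty$, let $b_n$ be given by \eqref{bn}, and let $\mathbb P_x$ be a limit point of $\mathbb P_x(b_n)$.

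\smallskip

{\rm(\textit{iii})} For every $x$, and every $g\in C_c^\infty$ such that $b$ is bounded near $\supp g$, the process $g(X(t))+\int_0^t(\Lambda g)(X(s))ds$, $t\geq0$, is a $\mathbb P_x$-martingale.

\smallskip

{\rm(\textit{iv})} Let $\int_{B_1(x)}|x-y|^{2-d}|b(y)|^2dy<\infty$, as is the case for a.e.\,$x$. Then $\zeta>0$ $\mathbb P_x$ a.s., $X$ solves \eqref{sde} on $[0,\zeta[$, and its law up to time $\zeta$ does not depend on the limit point. In particular, on $\{\zeta<\infty\}$ this local solution converges to a point of $\mathbb R^d$ as $t\uparrow\zeta$.
\end{theorem}

Thus a drift in $L^{d-1}$ may trap the process, but cannot make it jump or escape to infinity. For drifts in $M_{d-1}$, of any magnitude, (\textit{i}) is a Gaussian bound uniform in $x$ and $r$.

The following example shows that Theorems \ref{thm1} and \ref{thm2} are sharp.

\begin{example}
\label{ex1}
Write $x=(y,x_d)$, $y\in\mathbb R^{d-1}$, and let $0<\varepsilon<\delta\leq\frac12$. Define $\phi$ by $\phi(s)=s^2$ for $s\leq\delta$ and $\phi'(s)=2\delta^{d-1}s^{2-d}$ for $s\geq\delta$. Put
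$$
u:=\phi(|y|)+\varepsilon(x_d+3),\qquad b:=2(d-1)\mathbf 1_{\{|y|<\delta\}}\frac{(2y,\varepsilon)}{4|y|^2+\varepsilon^2}.
$$
Then $-\Delta u+b\cdot\nabla u=0$, $u>0$ in $B_2$, $u(0)=3\varepsilon$ and $\sup_{B_1}u\geq\delta^2$.

\smallskip

1) Let $\delta=\frac12$, $\varepsilon\downarrow0$. Since $E(0,1)\leq C\log\frac1\varepsilon$, the Harnack constant is at least $e^{cE(0,1)}$. So the form of the constant in Theorem \ref{thm1} cannot be improved.

\smallskip

2) We have $|b|\leq(d-1)|y|^{-1}\mathbf 1_{\{|y|<\delta\}}$. For $p<d-1$ this function is in $M_p$, and its $L^p$ norm on unit balls is arbitrarily small if $\delta$ is small. Letting $\varepsilon\downarrow0$, we see that Theorem \ref{thm1} and Corollary \ref{cor1}(\textit{i}) fail in $L^p$ and $M_p$, respectively, for every $p<d-1$.

\smallskip

3) Tightness fails as well. Let $X=(Y,X_d)$ start at $0$, and let $\tau$ be its exit time from $\{|y|<\delta,\ |x_d|<1\}$. Since $u(X)$ is a martingale up to $\tau$, we have $\mathbb E|Y(\tau)|^2\leq3\varepsilon$. Put $\psi(s):=(s+\varepsilon^2)\log(1+s\varepsilon^{-2})$, so that $\psi'\geq1$ and $\psi''=(s+\varepsilon^2)^{-1}$. For $s=|y|^2<\delta^2$,
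$$
(\Delta-b\cdot\nabla)\psi(|y|^2)=\frac{2(d-1)\varepsilon^2}{4s+\varepsilon^2}\psi'(s)+4s\psi''(s)\geq1.
$$
Hence $\mathbb E\tau\leq\mathbb E\psi(|Y(\tau)|^2)\leq(3\varepsilon+\varepsilon^2)\log(1+\varepsilon^{-2})\to0$ as $\varepsilon\downarrow0$, while $|X(\tau)|\geq\delta$. \qed
\end{example}

\begin{remark}
Example \ref{ex1} is in essence the only obstruction. By the minimum principle, a small value of $u$ persists along a valley that crosses every sphere, and at most points of such a one-dimensional set the cost $E$ is bounded on all scales. This does not yet control $u$ at the bottom of the valley, because for $d\geq3$ curves are polar. We reach the bottom by applying the unknown inequality to itself on an exponentially small scale, which gives $\Phi\leq C(1+\Phi)^\theta$, $\theta<1$, for its best constant $\Phi$.

Several ingredients are borrowed. The estimates for $\log u$ are Moser's \cite{Mo}. The selection of good radii is familiar from monotone Sobolev functions \cite{Ma} and from \cite{BS,AD}. The upper bound is derived from the lower one in the spirit of Krylov and Safonov \cite{KrS}. In the plane the drift need not be square integrable, and we use instead the similarity principle \cite{V}, Tolsa's theorem on analytic capacity \cite{T}, and a topological argument of the kind used by Serrin \cite{Se}.
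\end{remark}

\begin{remark}
Theorem \ref{thm2} does not assert that $X$ solves \eqref{sde} in the usual sense for all times; the Hardy drift shows that this is false. We do not prove uniqueness or the Markov property after time $\zeta$, nor tightness for $d=2$. Also, $L^{d-1}_{\loc}$ does not contain the class of \cite{KS1} when $d\geq3$, so the two results are complementary.
\end{remark}

\section{Preliminaries}

We use the following known facts.

\smallskip

$(\mathbf F_1)$ For bounded $b$, the operator $\Lambda$ obeys the weak and strong maximum principles. A positive supersolution in $B_2$ satisfies $u_{B_1}\leq C(d,\sigma,\|b\|_\infty)\inf_{B_1}u$. Subsolutions of $-\nabla\cdot a\nabla w=0$ satisfy $\sup_{B_{13/8}}w\leq C\|w_+\|_{L^2(B_{7/4})}$. See \cite[Theorems 8.1, 8.17--8.19]{GT}. For $d\geq3$ the Green function of $-\nabla\cdot a\nabla$ in a ball is at most $C|x-y|^{2-d}$ \cite{LSW}.

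\smallskip

$(\mathbf F_2)$ (Hardy--Littlewood) If $\nu$ is a finite measure on $\mathbb R$, then for all $r$ outside a set of measure at most $\frac1{10}$ we have $\nu([r-s,r+s])\leq Cs\,\nu(\mathbb R)$ for every $s>0$.

\smallskip

$(\mathbf F_3)$ (Carleson, see \cite[Ch.\,II, \S2]{S}) Let $\nu$ be a measure on $\mathbb R^d\times]0,\infty[$ with $\nu(B_s(y)\times]0,s])\leq Cs^d$ for all $y$, $s$. Then $\int(|f|_{B_s(x)})^q\,d\nu(x,s)\leq C_q\|f\|_q^q$ for $1<q<\infty$.

\smallskip

$(\mathbf F_4)$ Let $\mathcal C\beta:=\frac1{\pi z}\ast\beta$ be the Cauchy transform. Every continuum $\Gamma\subset\mathbb C$ carries a measure $\mu\geq0$ such that $\mu(B_s(z))\leq s$ for all discs, $\mu(\Gamma)\geq c\diam\Gamma$, and
$$
\mu\{|\mathcal C\beta|>t\}\leq C\|\beta\|_1/t,\quad t>0,
$$
for all bounded compactly supported $\beta$. Indeed, the analytic capacity of $\Gamma$ is at least $\frac14\diam\Gamma$. By Tolsa's theorem \cite{T}, it is comparable to the supremum of the masses of measures on $\Gamma$ with the above growth for which the Cauchy integral has norm at most $1$ in $L^2(\mu)$. For such measures the weak type estimate is proved in \cite{NTV}.

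\smallskip

The planar case of Theorem \ref{thm1} rests on the next lemma, whose proof is given in the appendix.

\begin{lemmaA}
Let $D\subset\mathbb R^2$ be a bounded domain and $D'\subset D$ a compact connected set. Let $h\in W^{2,q}_{\loc}(D)$, $q>2$, satisfy $0\leq h\leq1$ and $|\Delta h|\leq V|\nabla h|$, where $V$ is bounded. Put $E:=1+\int_DV$. Then
$$
\max_{D'}h\leq e^{CE}\bigl(\min_{D'}h\bigr)^\theta,
$$
where $C$ and $\theta>0$ depend only on $D$ and $D'$.
\end{lemmaA}

\section{Proof of Theorem \ref{thm1}}

By rescaling we may take $x=0$, $r=1$. Replacing $u$ by $u+\varepsilon$, we may assume $u>0$. Set $E:=E(0,1)$ and $v:=\log u$. In Lemmas \ref{lem_log}--\ref{lem_up}, $d\geq3$.

\begin{lemma}
\label{lem_log}
Let $u>0$ be a supersolution in $B_{2\rho}(x)$. Then
\begin{equation}
\label{log_eq}
-\nabla\cdot a\nabla v\geq\frac\sigma2|\nabla v|^2-\frac1{2\sigma}|b|^2,
\end{equation}
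\begin{equation}
\label{cacc}
\rho^2(|\nabla v|^2)_{B_{7\rho/4}(x)}\leq C\bigl(1+\rho^2(|b|^2)_{B_{2\rho}(x)}\bigr)\leq CE(x,\rho)^{\frac2{d-1}}.
\end{equation}
Moreover, $|v-v_{B_\rho(x)}|\leq CE(x,\rho)$ on at least three quarters of $B_\rho(x)$.
\end{lemma}

\begin{proof}
We have $-\nabla\cdot a\nabla v\geq a\nabla v\cdot\nabla v-b\cdot\nabla v$, which gives \eqref{log_eq}. Test \eqref{log_eq} with the square of a cutoff function to obtain the first inequality in \eqref{cacc}. The second one is H\"older's inequality, since $d-1\geq2$. The last assertion follows from the Poincar\'e and Chebyshev inequalities.
\end{proof}

The next lemma bounds the variation of $v$ over $n$ dyadic scales at a typical point of any set that meets all spheres. What matters is that the lower bound is sublinear in $n$. Put
$$
J:=[1,\tfrac32],\qquad\theta:=\tfrac12\ \text{ if }d=3,\qquad\theta:=\tfrac{d-3}{d-1}\ \text{ if }d\geq4.
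$$

\begin{lemma}
\label{lem_width}
Let $u>0$ be a supersolution in $B_2$, and let $J\ni r\mapsto x_r$ be a Borel map with $|x_r|=r$. There is a set $J'\subset J$ with $|J'|\geq\frac3{10}$ such that, for all $r\in J'$ and all integers $n\geq4$,
\begin{equation}
\label{good}
E(x_r,2^{-n})\leq CE,
\end{equation}
\begin{equation}
\label{width}
-CE^{1-\theta}n^\theta\leq v_{B_{2^{-n}}(x_r)}-v_{B_1}\leq C(n+E).
\end{equation}
\end{lemma}

\begin{proof}
Apply $(\mathbf F_2)$ to the image of the measure $\mathbf 1_{B_2}|b|^{d-1}dy$ under $y\mapsto|y|$. This gives \eqref{good} outside a set of radii of measure at most $\frac1{10}$.

Put $\rho_j:=2^{-j}$ and $B^j:=B_{\rho_j}(x_r)\subset B_{13/8}$, $j\geq3$. Consider the measure
$$
\nu:=\sum_{j\geq3}\rho_j^{d-1}\int_J\delta_{(x_r,\rho_j)}\,dr.
$$
Since $|\{r:x_r\in B_s(y)\}|\leq2s$, it satisfies the hypothesis of $(\mathbf F_3)$. Hence, given $q>1$ and $0\leq f\in L^q$, for all $r\in J$ outside a set of measure at most $\frac1{10}$,
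\begin{equation}
\label{carl}
\sum_{j\geq3}\rho_j^{d-1}(f_{B^j})^q\leq C\|f\|_q^q.
\end{equation}
We choose $f$ and $q$ below, and obtain $J'$ by removing the two exceptional sets from $J$. By \eqref{cacc} and the Poincar\'e inequality,
\begin{equation}
\label{poinc}
\|v-v_{B_1}\|_{L^2(B_{7/4})}\leq CE^{\frac1{d-1}},\qquad|v_{B^{j+1}}-v_{B^j}|\leq C\rho_j|\nabla v|_{B^j}.
\end{equation}
In particular, $|v_{B^4}-v_{B_1}|\leq CE^{\frac1{d-1}}$.

\smallskip

$(\mathbf a)$ Let $d=3$. Take $f:=\mathbf 1_{B_{7/4}}|\nabla v|$ and $q:=2$. By \eqref{cacc} and \eqref{carl}, $\sum_j(\rho_j|\nabla v|_{B^j})^2\leq CE$. By \eqref{poinc} and the Cauchy--Schwarz inequality, $|v_{B^n}-v_{B_1}|\leq CE^{\frac12}n^{\frac12}$. This gives both bounds in \eqref{width}.

\smallskip

$(\mathbf b)$ Let $d\geq4$. Take $f:=\mathbf 1_{B_2}|b|^2$ and $q:=\frac{d-1}2>1$, so that $\theta=1-\frac1q$. Put $\beta_j:=\rho_j^2f_{B^j}$. Then \eqref{carl} reads $\sum_j\beta_j^q\leq CE$. By \eqref{poinc}, and by \eqref{cacc} applied in $B^{j-1}$,
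$$
v_{B^n}-v_{B^4}\leq C\sum_{j=4}^{n}(1+\beta_{j-1})^{\frac12}\leq C\sum_{j=3}^n(1+\beta_j^q)\leq C(n+E).
$$
This is the upper bound.

For the lower bound, let $P\in W^{1,2}_0(B_2)$ solve $-\nabla\cdot a\nabla P=\frac1{2\sigma}f$. By $(\mathbf F_1)$, $0\leq P\leq C|\cdot|^{2-d}\ast f$. By \eqref{log_eq}, the function $v_{B_1}-v-P$ is a subsolution of $-\nabla\cdot a\nabla w=0$. So $(\mathbf F_1)$ and \eqref{poinc} give $v_{B_1}-v\leq P+CE^{\frac1{d-1}}$ in $B_{13/8}$. Finally,
\begin{align*}
P_{B^n}&\leq C\int\frac{f(z)\,dz}{(|z-x_r|+\rho_n)^{d-2}}\leq C\|f\|_1+C\sum_{j=3}^n\beta_j\\
&\text{(we apply H\"older's inequality to both terms)}\\
&\leq CE^{\frac1q}n^{1-\frac1q}.\qedhere
\end{align*}
\end{proof}

\begin{lemma}
\label{lem_low}
Every supersolution $u>0$ in $B_2$ satisfies $v_{B_1}\leq\min_{\bar B_1}v+CE$.
\end{lemma}

\begin{proof}
Fix $L<\infty$. Let $\Phi\geq0$ be the least constant such that
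\begin{equation}
\label{Phi}
(\log u)_{B_1}\leq\min_{\bar B_1}\log u+\Phi E(0,1)
\end{equation}
for all $a$ with ellipticity constant $\sigma$, all $b$ with $\|b\|_\infty\leq L$, and all positive supersolutions $u$ in $B_2$. By $(\mathbf F_1)$ and Jensen's inequality, $\Phi<\infty$. Rescaling a smaller ball to $B_2$ decreases $\|b\|_\infty$, so \eqref{Phi} applies in all smaller balls. We have to bound $\Phi$ independently of $L$.

Take such $a$, $b$, $u$, and put $m(r):=\min_{\bar B_r}u$. By the minimum principle, $m(r)=u(x_r)$ for some $x_r\in\partial B_r$. The set of such pairs $(r,x_r)$, $r\in J$, is compact, so $x_r$ can be chosen Borel in $r$. The function $m$ is positive and non-increasing. Apply $(\mathbf F_2)$ to the measure $-dm$ on $[1,\frac74]$. We find a radius $r$ in the set $J'$ of Lemma \ref{lem_width} such that
$$
m(r)-m(r+2\rho)\leq C\rho\,m(1)\quad\text{for all }\rho\leq\tfrac18.
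$$

Let $\rho=2^{-n}$, where $n\geq4$ is to be chosen, and $B:=B_\rho(x_r)$. The function
$$
\tilde u:=u-m(r+2\rho)+\rho\,m(1)
$$
is a positive supersolution in $B_{2\rho}(x_r)$, and $\tilde u(x_r)\leq C\rho\,m(1)$. By \eqref{Phi}, applied to $\tilde u$, and by \eqref{good},
$$
(\log\tilde u)_B\leq\log\bigl(C\rho\,m(1)\bigr)+C\Phi E.
$$
The two subsets of $B$ provided by Lemma \ref{lem_log} for $\tilde u$ and for $u$ have a common point $z$. At this point
$$
\tilde u(z)\leq e^{C_1(1+\Phi)E}\rho\,m(1),\qquad v_B\leq v(z)+CE,
$$
where $C_1$ does not depend on $n$.

Now let $n\geq4$ be the least integer with $2^n\geq e^{C_1(1+\Phi)E}$, so that $n\leq C(1+\Phi)E$. Then $u(z)\leq\tilde u(z)+m(1)\leq2m(1)$, and hence $v_B\leq\log m(1)+CE$. The lower bound in \eqref{width} gives
$$
v_{B_1}-\log m(1)\leq CE+CE^{1-\theta}n^\theta\leq C(1+\Phi)^\theta E.
$$
By the minimality of $\Phi$, we have $\Phi\leq C(1+\Phi)^\theta$. Since $\theta<1$ and $\Phi<\infty$, it follows that $\Phi\leq C$.
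\end{proof}

\begin{lemma}
\label{lem_up}
Every solution $u>0$ in $B_2$ satisfies $\max_{\bar B_1}v\leq v_{B_1}+CE$.
\end{lemma}

\begin{proof}
Normalize $v_{B_1}=0$. Put $M(r):=\max_{\bar B_r}u$ and $H(r):=\log M(r)$. We may assume $H(1)\geq1$. This time let $x_r\in\partial B_r$ be a Borel choice of a point with $u(x_r)=M(r)$. The function $1/H$ is non-increasing on $[1,\frac74]$, with values in $]0,1]$. By $(\mathbf F_2)$, there is $r\in J'$ such that
$$
\frac1{H(r)}-\frac1{H(r+2\rho)}\leq C_2\rho\quad\text{for all }\rho\leq\tfrac18.
$$

Write $H:=H(r)$ and $M:=M(r)$. Let $\rho=2^{-n}$, $n\geq4$, be such that $2C_2\rho H^2\leq1$. Then $H(r+2\rho)\leq2H$, hence $H(r+2\rho)-H\leq2C_2\rho H^2\leq1$, and so $M(r+2\rho)-M\leq4C_2\rho H^2M$. Thus
$$
\tilde u:=M(r+2\rho)-u+\rho M
$$
is a positive solution in $B_{2\rho}(x_r)$ with $\tilde u(x_r)\leq C\rho H^2M$. By Lemmas \ref{lem_low} and \ref{lem_log}, and by \eqref{good}, there is a point $z\in B:=B_\rho(x_r)$ such that
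$$
\tilde u(z)\leq e^{C_3E}\rho H^2M,\qquad v_B\geq v(z)-CE.
$$

Choose the least $n\geq4$ for which both $2C_2\rho H^2\leq1$ and $e^{C_3E}\rho H^2\leq\frac12$. Then $n\leq C(E+\log H)$ and $u(z)\geq M/2$. The upper bound in \eqref{width} gives
$$
H\leq v_B+CE\leq C(n+E)\leq C(E+\log H).
$$
Therefore $H(1)\leq H\leq CE$.
\end{proof}

For $d\geq3$, Lemmas \ref{lem_low} and \ref{lem_up} yield (\textit{i}). Under the hypothesis of (\textit{ii}), Lemma \ref{lem_log} gives $v_{B_1}\geq-CE$, so Lemma \ref{lem_low} yields (\textit{ii}).

\medskip

Let $d=2$, $a=I$. Put
$$
Q:=\,]-\tfrac75,\tfrac75[\,\times\,]1,\tfrac65[,\qquad S:=[-\tfrac65,\tfrac65]\times\{\tfrac{11}{10}\},
$$
so that $\bar Q\subset B_2$. By a crossing of $Q$ we mean a path in $[-\frac65,\frac65]\times[1,\frac65]$ that joins the two horizontal sides of $Q$.

\begin{lemma}
\label{lem_cross}
Let $u>0$ be a solution in $B_2\subset\mathbb R^2$. If $u\geq M$ on a crossing $\Gamma$ of $Q$, then $u\geq e^{-CE}M$ on $S$.
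\end{lemma}

\begin{proof}
Let $h^\pm(x)$ be the probability that the solution to \eqref{sde} started at $x\in Q$ leaves $Q$ through the side $x_1=\pm\frac75$. Then $\Lambda h^+=0$ in $Q$. Up to the open right side of $Q$, the function $h^+$ is locally in $W^{2,4}$, and it equals $1$ on that side. Extend it to $D:=\,]-\frac75,\frac{21}5[\,\times\,]1,\frac65[$ by
$$
h^+(\tfrac{14}5-x_1,x_2):=2-h^+(x_1,x_2).
$$
Then $h^+/2$ satisfies the hypotheses of Lemma A, with $V$ the even extension of $|b|$. Take $D':=[-\frac65,\frac75]\times\{\frac{11}{10}\}$. Since $h^+=1$ at the right end of $D'$, Lemma A gives $h^+\geq e^{-CE}$ on $S$. The same is true of $h^-$.

Let $x\in S\setminus\Gamma$. A path that joins the vertical sides of $Q$ within $\bar Q$ must meet $\Gamma$, so $\Gamma$ separates $x$ from at least one of these sides. Hence the process hits $\Gamma$ before it leaves $Q$ with probability at least $h^+(x)\wedge h^-(x)$. Up to that time $u(X)$ is a positive martingale, and so $u(x)\geq e^{-CE}M$.
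\end{proof}

Let $M:=\max_{\bar B_1}u$. By the maximum principle, the set $\{u>M/2\}$ contains a path from $\bar B_1$ to the boundary of the square $[-\frac65,\frac65]^2$. Stop the path when it first reaches this boundary. It then contains a crossing of one of the four rectangles obtained by rotating $Q$ through multiples of $\pi/2$. Each rotated copy of $S$ contains crossings of the two neighbouring rectangles. So three successive applications of Lemma \ref{lem_cross} give $u\geq e^{-CE}M$ on all four copies of $S$. These contain the boundary of $[-\frac{11}{10},\frac{11}{10}]^2\supset B_1$, and the minimum principle yields (\textit{i}). Theorem \ref{thm1} is proved.

\begin{proof}[Proof of Corollaries \ref{cor1} and \ref{cor2}]
Apply Theorem \ref{thm1}(\textit{i}) to the functions $u-\inf_{B_{2s}(x)}u$ and $\sup_{B_{2s}(x)}u-u$. We obtain
\begin{equation}
\label{osc}
\osc_{B_s(x)}u\leq\bigl(1-e^{-CE(x,s)}\bigr)\osc_{B_{2s}(x)}u.
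\end{equation}
Iteration gives Corollary \ref{cor1}(\textit{i}). For (\textit{ii}), apply Theorem \ref{thm1}(\textit{i}) to $u-\inf_{\mathbb R^d}u$ along radii $r\to\infty$ for which $E(0,r)$ stays bounded.

In Corollary \ref{cor2}, Theorem \ref{thm1} bounds $\log u_n$ locally uniformly, and \eqref{cacc} then bounds $u_n$ in $W^{1,2}_{\loc}$. Since $b_n\to b$ in $L^2$, we can pass to the limit in the equation along a subsequence. As $|b_n|\leq|b|$, \eqref{osc} gives power decay of the essential oscillation of $u$ at every point $x$ with $\limsup_{s\downarrow0}E(x,s)<\infty$, locally uniformly if $b\in M_{d-1}$. By H\"older's inequality, this condition holds whenever $s^{p-d}\int_{B_s(x)}|b|^p\to0$, which is the case for $\mathcal H^{d-p}$ a.e.\,$x$.
\end{proof}

\section{Proof of Theorem \ref{thm2}}

By rescaling, it suffices to prove (\textit{i}) for $x=0$, $r=1$. Let $\tau$ be the exit time from $B_1$, and $E:=E(0,1)$.

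\begin{lemma}
\label{lem_exit}
Let $b$ be bounded. For every $\lambda>0$, $\mathbb E_0e^{-\lambda\tau}\leq2\exp\bigl(-e^{-CE}\sqrt\lambda\bigr)$.
\end{lemma}

\begin{proof}
The function $u(x):=\mathbb E_xe^{-\lambda\tau}$ satisfies $\Lambda u=-\lambda u$ and $0<u\leq1$ in $B_1$. So $M(r):=\max_{\bar B_r}u$ is attained on $\partial B_r$. Put $\rho:=A\sqrt{E/\lambda}$, where $A=A(d)$ is to be chosen. If $\rho>\frac14$, the assertion is trivial for a suitable $C$.

Otherwise $k:=\lfloor\frac1{4\rho}\rfloor\geq\frac1{8\rho}$. Among the shells $\{4i\rho\leq|y|<4(i+1)\rho\}$, $0\leq i<k$, at least $k/2$ carry an integral of $|b|^{d-1}$ not exceeding $2E/k\leq16\rho E$. Fix such a shell. Put $M_+:=M(4(i+1)\rho)$, and let $y$ be a maximum point of $u$ on the sphere of radius $(4i+2)\rho$. The ball $B_{2\rho}(y)$ lies in the shell, so $E(y,\rho)\leq17E$.

In this ball, $w:=2M_+-u$ takes values in $[M_+,2M_+]$ and satisfies $\Lambda w=\lambda u$. Test this equation with $\eta^2/w$, where $\eta$ is a cutoff function. As in Lemma \ref{lem_log},
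$$
\lambda\int\eta^2\frac uw\leq C\int\bigl(|\nabla\eta|^2+\eta^2|b|^2\bigr),
$$
and hence $u_{B_\rho(y)}\leq CEM_+/(\lambda\rho^2)=CM_+/A^2$. Fix $A$ so that this is at most $M_+/4$. Then the non-negative supersolution $M_+-u$ is at least $M_+/2$ on half of $B_\rho(y)$. By Theorem \ref{thm1}(\textit{ii}),
$$
M(4i\rho)\leq u(y)\leq(1-e^{-CE})M(4(i+1)\rho).
$$
Multiplying over the selected shells, we get $u(0)\leq\exp(-e^{-CE}k/2)$. It remains to note that $k\geq\sqrt\lambda/(8A\sqrt E)$.
\end{proof}

\smallskip

(\textit{i}) Let $\gamma:=e^{-CE}$ be the constant of Lemma \ref{lem_exit}. Then $\mathbb P_0[\tau\leq t]\leq2e^{\lambda t-\gamma\sqrt\lambda}$. Take $\sqrt\lambda=\gamma/(2t)$ and enlarge $C$.

\smallskip

(\textit{ii}) By (\textit{i}), for every fixed $r\leq\frac12$,
$$
\sup_{n,z}\mathbb P_z(b_n)\Bigl[\sup_{s\leq t}|X(s)-z|\geq r\Bigr]=o(t)\quad\text{as }t\downarrow0.
$$
Together with the Markov property, this gives tightness \cite[Sect.\,7]{B}.

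\smallskip

(\textit{iii}) Let $b$ be bounded on an open set $\Omega\supset\supp g$, so that $b_n=b$ on $\Omega$ for large $n$. Let $\chi\in C_c^\infty(\Omega)$ equal $1$ on a compact neighbourhood $F$ of $\supp g$. Fix a large $\lambda$. For a bounded $\psi\geq0$ supported in $F$, the function $w:=(\lambda-\Delta+\mathbf 1_\Omega b\cdot\nabla)^{-1}\psi$ belongs to $W^{2,2d}$, and $\|w\|_{C^1}\leq C'\|\psi\|_{2d}$. We have $|\Lambda(b_n)(\chi w)-\psi|\leq C'\|\psi\|_{2d}$. Here and below $C'$ depends on $b$, $\Omega$, $\chi$, but not on $n$ or $\psi$. It\^o's formula gives
$$
\mathbb E_{\mathbb P_x(b_n)}\int_0^t\psi(X(s))ds\leq C'(1+t)\|\psi\|_{2d}.
$$
This bound passes to $\mathbb P_x$, first for continuous $\psi$ and then for Borel $\psi$. So $b\cdot\nabla g$ can be replaced by a continuous function, with an error that is small uniformly in $n$. The martingale property under $\mathbb P_x(b_n)$ therefore passes to the limit.

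\smallskip

(\textit{iv}) Let $\mathbb W:=\mathbb P_x(0)$, and write $X=x+\sqrt2\,W$ under $\mathbb W$. The hypotheses give $\mathbb E_{\mathbb W}\int_0^t|b(X(s))|^2ds<\infty$ for all $t$. Hence, $\mathbb W$ a.s., $\zeta_k>0$, and either $\zeta_k=k$ or $\int_0^{\zeta_k}|b(X(s))|^2ds=k$. Put
$$
Z_k(b):=\exp\Bigl(-\frac1{\sqrt2}\int_0^{\zeta_k}b(X(s))\cdot dW(s)-\frac14\int_0^{\zeta_k}|b(X(s))|^2ds\Bigr).
$$
Up to time $\zeta_k$, the measure $\mathbb P_x(b_n)$ has density $Z_k(b_n)$ with respect to $\mathbb W$, where $\zeta_k$ is still defined by $b$. By Novikov's condition and Scheff\'e's lemma, $Z_k(b_n)\to Z_k(b)$ in $L^1(\mathbb W)$.

Along a further subsequence, the laws of $(X,\zeta_k)$ under $\mathbb P_x(b_n)$ converge to the law of a pair $(X,T)$, where $X$ has law $\mathbb P_x$. The map $(X,T)\mapsto(X(\cdot\wedge T),T)$ is continuous. So $(X(\cdot\wedge T),T)$ has the same law as $(X(\cdot\wedge\zeta_k),\zeta_k)$ under $Z_k(b)\mathbb W$. By the alternative noted above, this forces $T=\zeta_k(X)$ a.s. Thus $\mathbb P_x$ coincides with $Z_k(b)\mathbb W$ up to time $\zeta_k$, and Girsanov's theorem gives \eqref{sde} on $[0,\zeta_k]$ for every $k$. The last assertion holds because $\mathbb P_x$ is a measure on continuous trajectories. Theorem \ref{thm2} is proved.

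\section*{Appendix: Proof of Lemma A}

We may assume that $h$ is not constant. Then $h>0$, and $h$ has no local extrema, by the strong maximum principle. Identify $\mathbb R^2$ with $\mathbb C$. The function $F:=\partial_zh$ satisfies $|\nabla h|=2|F|$ and $|\partial_{\bar z}F|\leq\frac12V|F|$. Put $\beta:=\partial_{\bar z}F/F$ on $D\cap\{F\neq0\}$, and $\beta:=0$ elsewhere. Then $\beta$ is bounded and $\|\beta\|_1\leq E$. The function $\omega:=\mathcal C\beta$ is continuous, $\partial_{\bar z}\omega=\beta$, and
$$
f:=e^{-\omega}F\quad\text{is holomorphic in }D.
$$
In particular, the critical points of $h$ are isolated.

By $(\mathbf F_4)$, there is an absolute constant $A$ with the following property. If $\Gamma$ is a continuum, $\diam\Gamma\geq\rho$, and $Z$ is a Borel set with $\mathcal H^1(Z)\leq3\rho/A$, then the measure $\mu$ of $(\mathbf F_4)$ satisfies
\begin{equation}
\label{star}
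\tag{$\star$}
\mu\bigl(\{z\in\Gamma\setminus Z:|\omega(z)|\leq AE/\rho\}\bigr)\geq c\rho.
\end{equation}
Here we used that $\mu\leq C\mathcal H^1$.

\smallskip

$(\mathbf a)$ \textit{Let $\bar B_\rho(y)\subset D$ and $t>0$. There is a path $\Gamma\subset\bar B_\rho(y)$ from $y$ to $\partial B_\rho(y)$ such that $\mathcal H^1(\Gamma\cap\{|\nabla h|>t\})\leq3h(y)/t$.}

Let $\ell(z)$ be the infimum of $\mathcal H^1(\Gamma\cap\{|\nabla h|>t\})$ over all paths $\Gamma$ from $y$ to $z$ in $\bar B_\rho(y)$. The function $\ell$ is $1$-Lipschitz, and is locally constant on $\{|\nabla h|<t\}$. Let $z$ minimize $h+\frac t2\ell$ over $\bar B_\rho(y)$. If $z$ were an interior point, we would have $|\nabla h(z)|\leq t/2$. Then $\ell$ would be constant near $z$, and $z$ would be a local minimum of $h$, which is impossible. So $z\in\partial B_\rho(y)$, and $\frac t2\ell(z)\leq h(y)$. This proves $(\mathbf a)$.

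\smallskip

$(\mathbf b)$ \textit{There is an absolute constant $\vartheta\in]0,1[$ such that, whenever $\bar B_{2\rho}(y)\subset D$,}
\begin{equation}
\label{starstar}
\tag{$\star\star$}
\sup_{B_\rho(y)}|f|\leq\Bigl(\frac{Ah(y)}\rho\,e^{AE/\rho}\Bigr)^{\vartheta}\Bigl(\sup_{B_{2\rho}(y)}|f|\Bigr)^{1-\vartheta}.
\end{equation}

Use $(\mathbf a)$ with $t:=Ah(y)/\rho$, and then \eqref{star} with $Z:=\Gamma\cap\{|\nabla h|>t\}$. We obtain a compact set $G\subset\bar B_\rho(y)$ with $\mu(G)\geq c\rho$ on which $|f|\leq\varepsilon:=te^{AE/\rho}$. Put $N:=\sup_{B_{2\rho}(y)}|f|$; we may assume $\varepsilon<N$. Let $U$ be the Green potential of $\mathbf 1_G\mu$ in $B_{2\rho}(y)$. By the growth of $\mu$, it is continuous and $U\leq C\rho$. Also $U\geq c\rho$ on $B_\rho(y)$. The maximum principle in $B_{2\rho}(y)\setminus G$ gives
$$
\log|f|\leq\log N-\frac U{C\rho}\log\frac N\varepsilon,
$$
and \eqref{starstar} follows.

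\smallskip

$(\mathbf c)$ Let $r_0:=\dist(D',\partial D)$. For $0<r\leq r_0$, let $\varphi(r)$ be the maximum of $\log_+|f|$ over $\{z\in D:\dist(z,\partial D)\geq r\}$. Since $h\leq1$, \eqref{starstar} with $2\rho=r-s$ gives
$$
\varphi(r)\leq(1-\vartheta)\varphi(s)+\frac{CE}{r-s},\quad0<s<r.
$$
Fix $\kappa\in]1-\vartheta,1[$ and iterate along the radii $\frac r2(1+\kappa^j)$, $j\geq0$. As $\varphi(r/2)<\infty$, we obtain $\varphi(r)\leq CE/r$.

From now on $\rho:=r_0/4$, and the constants may depend on $D$, $D'$. We have shown that $|f|\leq e^{CE}$ in the $3\rho$-neighbourhood of $D'$. Let $y$ be a minimum point of $h$ on $D'$. By \eqref{starstar}, $|f|\leq e^{CE}h(y)^\vartheta$ on $B_\rho(y)$. Apply the three circles theorem, with radii $\rho$, $2\rho$, $3\rho$, along a chain of discs centred in $D'$. This gives
$$
|f|\leq e^{CE}h(y)^\theta\quad\text{in the closed $\rho$-neighbourhood $D''$ of $D'$},
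$$
for some $\theta\in]0,1[$.

\smallskip

$(\mathbf d)$ Let $s$ lie between $\min_{D'}h$ and $\max_{D'}h$, and not be one of the countably many critical values of $h$. Choose $z\in D'$ with $h(z)=s$. The level curve of $h$ through $z$ cannot stay in $B_\rho(z)$, since it would then be closed and $h$ would have an extremum inside it. So it contains an arc in $D''$ of diameter at least $\rho$. Put $G:=D''\cap\{|\omega|\leq AE/\rho\}$. By \eqref{star} with $Z=\varnothing$, we have $\mathcal H^1(G\cap\{h=s\})\geq c\rho$. The coarea formula and $(\mathbf c)$ give
$$
c\rho\,\osc_{D'}h\leq\int_G|\nabla h|\leq2|D|\,e^{AE/\rho}\sup_{D''}|f|\leq e^{CE}h(y)^\theta.
$$
Since $h(y)\leq h(y)^\theta$, Lemma A follows.

\end{document}
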